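\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ord}{ord}

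\title{A determinant proof of the Galois bound for CM points in $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Tsimerman's lower bound for Galois orbits of CM points, which is the arithmetic input to the Andr\'e-Oort conjecture for $\A_g$. An estimate for one determinant replaces both the averaged Colmez formula and the Masser-W\"ustholz isogeny theorem, and Faltings heights do not appear. The proof yields any exponent below $1/(2g)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A_g$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$. For this space the Andr\'e-Oort conjecture reads as follows.

\begin{conj}\label{AO}
The maximal special subvarieties of any irreducible closed subvariety of $\A_g$ are finite in number.
\end{conj}

Pila and Tsimerman \cite{PT} reduced this statement to a lower bound for Galois orbits of special points, proposed by Edixhoven \cite{EMO}. That bound was obtained under the Generalized Riemann Hypothesis in \cite{JT,UY}, unconditionally for $g\le 6$ in \cite{JT}, and finally for all $g$ by Tsimerman \cite{T}. His proof combines the averaged Colmez formula \cite{AGHM,YZ} with the isogeny estimates of Masser and W\"ustholz \cite{MW}. Binyamini, Schmidt and Yafaev \cite{BSY} later replaced the isogeny estimates by a point-counting theorem, keeping the Colmez formula. Recent preprints \cite{OAI1,Liu} announce zero-free half-planes for Hecke $L$-functions. These offer another route, through the small split primes used in the conditional proofs, but again by way of a deep theorem.

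We prove the main theorem of \cite{T}, with an explicit exponent, using none of these results.

\begin{thm}\label{main}
Let $E$ be a CM field of degree $2g$ with a primitive CM type $\Phi$. Let $A$ be a complex abelian variety of dimension $g$ with endomorphism ring $\Oo_E$ and CM type $\Phi$. Then for every $\eps>0$ its field of moduli\footnote{We take $\Q(A)$ to be the fixed field of $\{\sigma\in\Aut(\C):A^\sigma\cong A\}$. It lies in every field of definition of $A$, and in the field of moduli of $A$ with any polarization, so the bound holds for those fields too.} satisfies
$$[\Q(A):\Q]\gg_{g,\eps}|\Disc(E)|^{\frac1{2g}-\eps}.$$
\end{thm}

We use the main theorem of complex multiplication and the Brauer-Siegel theorem, as does \cite{T}. Beyond these we need only textbook facts, such as B\'ezout's theorem and Minkowski's theorem on successive minima.

\subsection{Proof sketch of Theorem \ref{main}}

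Put $D=|\Disc(E)|$ and $d=[\Q(A):\Q]$. Let $L$ be the normal closure of $E$, and embed $E$ in $\C^g$ by $\Phi$. Complex multiplication attaches to each prime $\fp$ of $L$ an ideal $r(\fp)$ of $E$ whose elements, viewed as vectors, vanish modulo $\fp$. These ideals occupy only $O(d)$ ideal classes.

Consider the primes of norm at most $X$ for which $r(\fp)$ has a generator $w$ with $w\ol w=N\fp$. Take the points of $\Oo_E$ in a ball whose radius is a large multiple of $\sqrt X$; there are about $X^g/\sqrt D$ of them. Since $A$ is simple, for $X\geq D^{2g}$ they lie on no hypersurface of degree $k$, for some $k$ of order $XD^{-1/(2g)}$. So we can evaluate the $M$ monomials of degree at most $k$ at $M$ of these points and get a nonzero determinant, of logarithmic size $O(Mk\log X)$. Modulo $\fp$, however, the points collapse along progressions of difference $w$, and so $\fp$ divides the determinant at least $M/2$ times. This leaves room for only $O(k)$ such primes.

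The other classes are handled by replacing $\Oo_E$ with an ideal. Thus $L$ has $O(dD^{-1/(2g)}X)$ primes of norm at most $X$, for all $X\ge D^{2g}$. By the Brauer-Siegel theorem this forces $dD^{-1/(2g)}\gg D^{-\eps}$.

\subsection{Paper outline}

Section 2 collects classical facts about complex multiplication, zeta functions and lattices. Section 3 contains the determinant argument, and Section 4 proves Theorem \ref{main}. In Section 5 we run the same proof for an arbitrary special point and deduce Conjecture \ref{AO} from \cite{PT}.

\subsection{Acknowledgements}

Comparing the size of a determinant with its divisibility is the method of Bombieri-Pila, Heath-Brown and Salberger \cite{BP,HB,Sa}. In one variable our use of it amounts to Gallagher's larger sieve \cite{Ga}. The principle that a set occupying few residue classes lies on a hypersurface of low degree is due to Helfgott-Venkatesh and Walsh \cite{HV,Wa}. Lemma \ref{zero} is a known zero estimate going back to Masser \cite{Ma}; we include the standard geometric proof, see \cite{Mo,Ph}. Lemma \ref{index} is also standard, and its step concerning units appears in \cite[\S5]{T}.

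The closest earlier argument, and the one that suggested ours, is OpenAI's exclusion of Landau-Siegel zeros by an interpolation determinant \cite{OAI2}. Kerr \cite{Ke} and Banks \cite{Ba} have recast it using Masser's zero estimate. In those papers the divisibility comes from the Frobenius congruence, at primes smaller than the degree of the polynomials. The new point here is that the short vectors supplied by complex multiplication give divisibility at primes much larger than that degree.

\section{Background}

Implied constants depend only on $g$, unless further dependence is indicated. For $z\in\C^g$ we put $\|z\|=\max_i|z_i|$. Lattices in $\C^g$ have rank $2g$, subspaces are complex linear, and for a lattice $\Lambda$ we write
$$\Lambda(B)=\{x\in\Lambda:\|x\|\le B\}.$$

\subsection{Complex Multiplication}\label{cm}

Let $E$, $\Phi=\{\phi_1,\dots,\phi_g\}$ and $A$ be as in Theorem \ref{main}, and put $D=|\Disc(E)|$. Let $L\subset\C$ be the compositum of the fields $\phi_i(E)$. It is Galois over $\Q$, of degree $n\le(2g)!$. The root discriminant of a compositum is at most the product of the root discriminants, so $|\Disc(L)|\le D^{n/2}$.

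We identify $x\in E$ with $(\phi_1(x),\dots,\phi_g(x))\in\C^g$. Every embedding of $E$ is some $\phi_i$ or $\ol{\phi_i}$, so all conjugates of all coordinates of $x$ have absolute value at most $\|x\|$. A fractional ideal $\fc$ becomes a lattice of covolume $2^{-g}N\fc\sqrt D$. As $\Phi$ is primitive, the torus $\C^g/\fc$ is simple \cite[\S8.2]{Sh}. In other words,
\begin{equation}\label{simple}
\rank(\fc\cap W)<2\dim W\quad\text{for every subspace }0\ne W\subsetneq\C^g.
\end{equation}

Let $J$ be the group of fractional ideals of $L$. The reflex norm of $\fa\in J$ is the fractional ideal
$$r(\fa)=\prod_{\phi\in\Phi}\phi^{-1}\big(N_{L/\phi(E)}\fa\big)$$
of $E$. It satisfies $r(\fa)\ol{r(\fa)}=N\fa\cdot\Oo_E$, and so has norm $(N\fa)^g$. For a prime $\fp$ of $L$ and $\phi\in\Phi$ we have $\phi(r(\fp))\subset N_{L/\phi(E)}\fp\subset\fp$. Hence
\begin{equation}\label{vanish}
\text{every element of $r(\fp)$ has all its coordinates in $\fp$.}
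\end{equation}

We use the main theorem of complex multiplication \cite[Theorem 18.6]{Sh} in the following form. Write $A(\C)\cong\C^g/\fc$. If $\sigma\in\Aut(\C/L)$ acts on the Hilbert class field of $L$ as the Artin symbol of $\fa$, then $A^\sigma(\C)\cong\C^g/r(\fa)^{-1}\fc$, compatibly with the actions of $\Oo_E$.

\begin{lem}\label{index}
Let $J_0$ be the group of those $\fa\in J$ for which $r(\fa)$ has a generator $\alpha$ with $\alpha\ol\alpha=N\fa$. Then $[J:J_0]\ll[\Q(A):\Q]$.
\end{lem}

\begin{proof}
Let $J_1$ be the kernel of $r:J\to\Cl(E)$. By the main theorem, the conjugates of $A$, taken with their $\Oo_E$-actions, fall into at least $[J:J_1]$ isomorphism classes. An abelian variety with endomorphism ring $\Oo_E$ carries at most $2g$ such actions. Thus $[J:J_1]\le 2g[\Q(A):\Q]$.

Let $U$ be the unit group of the maximal real subfield of $E$. For $\fa\in J_1$ write $r(\fa)=(\alpha)$. Then $\fa\mapsto\alpha\ol\alpha/N\fa$ defines a homomorphism from $J_1$ to $U/\{u\ol u:u\in\Oo_E^\times\}$ with kernel $J_0$. The target is a quotient of $U/U^2$, which has order $2^g$.
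\end{proof}

\subsection{The Brauer-Siegel Theorem}

Let $\kappa_L$ be the residue of $\zeta_L$ at $1$, and let $\pi_L(X)$ be the number of primes of $L$ of norm at most $X$. The following inequalities are the two halves of the Brauer-Siegel theorem \cite[Chapter XVI, \S\S1--2]{La}. The second expresses the positivity of the integrals in Hecke's formula for $\zeta_L$.

\begin{thm}\label{BS}
If $L/\Q$ is Galois of degree $n$, then for $\eps>0$ and $0<t\le1$,
$$|\Disc(L)|^{-\eps}\ll_{n,\eps}\kappa_L\ll_n t\,|\Disc(L)|^{t/2}\zeta_L(1+t).$$
\end{thm}

\begin{cor}\label{primes}
Let $L/\Q$ be Galois of degree $n$, and let $X_0\ge\max(3,|\Disc(L)|)$. If $\pi_L(X)\le\eta X$ for all $X\ge X_0$, then $\eta\gg_{n,\eps}X_0^{-\eps}$ for every $\eps>0$.
\end{cor}

\begin{proof}
We may assume that $0<\eta\le1/\log X_0$. We have
$$\log\zeta_L(1+\eta)=\sum_\fp N\fp^{-1-\eta}+O_n(1).$$
The primes of norm at most $X_0$ contribute at most $n\sum_{p\le X_0}1/p=n\log\log X_0+O_n(1)$. By partial summation, the others contribute at most
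$$(1+\eta)\int_{X_0}^\infty\pi_L(X)X^{-2-\eta}\,dX\le2\eta\int_1^\infty X^{-1-\eta}\,dX=2.$$
Thus $\zeta_L(1+\eta)\ll_n(\log X_0)^n$. As $|\Disc(L)|^{\eta}\le e$, Theorem \ref{BS} with $t=\eta$ gives $X_0^{-\eps/2}\ll_{n,\eps}\eta(\log X_0)^n$.
\end{proof}

\subsection{Lattice Points}

For any lattice $\Lambda$, any $B>0$ and any $t\ge1$ we have
\begin{equation}\label{doubling}
|\Lambda(tB)|\ll t^{2g}|\Lambda(B)|.
\end{equation}
Indeed, the ball of radius $tB$ is covered by $O(t^{2g})$ sets of diameter at most $B$, and each of these contains at most $|\Lambda(B)|$ points of $\Lambda$.

\begin{lem}\label{lattice}
Suppose that $\Lambda(\lambda)$ spans $\C^g$ over $\R$, and let $B\ge2g\lambda$.
\begin{enumerate}
\item[(a)] We have $|\Lambda(B)|\asymp B^{2g}/\covol(\Lambda)$.
\item[(b)] If $W$ is a subspace of codimension $j$ with $\rank(\Lambda\cap W)<2\dim W$, then $\Lambda(B)$ meets $\gg(B/\lambda)^{2j+1}$ cosets of $W$.
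\end{enumerate}
\end{lem}

\begin{proof}
Choose an $\R$-basis $v_1,\dots,v_{2g}$ of $\C^g$ in $\Lambda(\lambda)$. Every point of $\C^g$ lies within $g\lambda\le B/2$ of $\Lambda$, so $\Lambda$ has a fundamental domain inside the ball of radius $B/2$. Its translates by $\Lambda(B)$ cover that ball and lie in the ball of radius $3B/2$. This gives (a).

In (b), the image of $\Lambda$ in $\C^g/W$ has rank at least $2j+1$. So some $2j+1$ of the $v_i$ are independent over $\Z$ modulo $W$. Their combinations with integer coefficients in $[0,B/(2g\lambda)]$ lie in $\Lambda(B)$ and are distinct modulo $W$.
\end{proof}

Let $\fc$ be an ideal of $\Oo_E$ of norm $Q^g$. A nonzero $x\in\fc$ has $\|x\|^{2g}\ge N_{E/\Q}(x)\ge Q^g$, so the $2g$ successive minima of $\fc$ are all at least $\sqrt Q$. By Minkowski's theorem their product is $\ll Q^g\sqrt D$. Therefore
\begin{equation}\label{minima}
\fc(\lambda)\text{ spans $\C^g$ over $\R$, for some }\lambda\ll\sqrt{QD}.
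\end{equation}

\section{The determinant}

We start with the zero estimate which makes our determinant nonzero. For $\Sigma\subset\C^g$, let $\Sigma_i$ be the set of sums of $i$ elements of $\Sigma$, repetitions allowed, with $\Sigma_0=\{0\}$.

\begin{lem}\label{zero}
Let $\Sigma\subset\C^g$ be a finite set containing $0$. Suppose that a nonzero polynomial $P$ of degree at most $k$ vanishes on $\Sigma_g$. Then there is a subspace $W$, of some codimension $j\ge1$, such that $\Sigma$ meets at most $k^j$ cosets of $W$.
\end{lem}

\begin{proof}
Let $Z_i=\{z\in\C^g:P(z+s)=0\text{ for all }s\in\Sigma_i\}$. Then
$$\C^g\ne Z_0\supset Z_1\supset\dots\supset Z_g\ni0,\qquad Z_{i+1}+\Sigma\subset Z_i.$$
Hence $Z_i$ and $Z_{i+1}$ have the same dimension $a<g$ for some $i$. Let $V$ be an irreducible component of $Z_{i+1}$ of dimension $a$. Each translate $V+s$ with $s\in\Sigma$ is an $a$-dimensional component of $Z_i$. Such components of $Z_i$ are also components of the zero set of $g-a$ general linear combinations of its defining equations. By B\'ezout's theorem there are at most $k^{g-a}$ of them.

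The stabilizer $W=\{z:V+z=V\}$ is a Zariski closed subgroup of $\C^g$, hence a subspace, and its codimension is at least $g-a$. The distinct translates $V+s$ correspond to the cosets of $W$ that meet $\Sigma$.
\end{proof}

The next proposition is the heart of the proof.

\begin{prop}\label{det}
Let $L\subset\C$ be a number field of degree $n$. Let $\Lambda\subset\Oo_L^g$ be a lattice in $\C^g$ such that, for each $x\in\Lambda$, all conjugates of all coordinates of $x$ have absolute value at most $\|x\|$. Let $T\ge2$ and $0<c\le1$. Suppose that for every $B\ge T$ and every subspace $W$ of codimension $j\ge1$,
\begin{equation}\label{spread}
\Lambda(B)\text{ meets at least }c|\Lambda(B)|^{j/g}\text{ cosets of }W.
\end{equation}
Let $\mathcal P$ be the set of primes $\fp$ of $L$ for which some nonzero $w\in\Lambda(T)$ has all its coordinates in $\fp$. Then
$$\sum_{\fp\in\mathcal P}\log N\fp\ll_{n,c}|\Lambda(T)|^{1/g}\log T.$$
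\end{prop}

\begin{proof}
Put $B=mT$, where the positive integer $m$ will be chosen in terms of $g$ and $c$. Let $k\ge0$ be the largest integer strictly less than $c|\Lambda(B)|^{1/g}$. Let $\mu_1,\dots,\mu_M$ be the monomials in $g$ variables of degree at most $k$, so that
\begin{equation}\label{M}
M=\binom{k+g}{g}\ge\frac{(k+1)^g}{g!}\ge\frac{c^g}{g!}|\Lambda(B)|.
\end{equation}
We have $k^j<c|\Lambda(B)|^{j/g}$ for all $j\geq1$. By \eqref{spread} and Lemma \ref{zero} with $\Sigma=\Lambda(B)$, no nonzero polynomial of degree at most $k$ vanishes on $\Lambda(gB)$. So there are $x_1,\dots,x_M\in\Lambda(gB)$ for which
$$\Delta=\det\big(\mu_l(x_i)\big)_{i,l}$$
is a nonzero element of $\Oo_L$.

Take $\fp\in\mathcal P$ and a corresponding vector $w$. A coset of $\Z w$ that contains $x_i$ also contains the $m$ points $x_i+w,\dots,x_i+mw$ of $\Lambda((g+1)B)$. By \eqref{doubling} and \eqref{M}, the number of cosets of $\Z w$ occupied by the $x_i$ is therefore at most
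$$\frac{|\Lambda((g+1)B)|}{m}\le\frac{CM}{m},$$
where $C$ depends only on $g$ and $c$. We choose $m=\lceil2C\rceil$, so that there are at most $M/2$ cosets. Points in the same coset give rows that are congruent modulo $\fp$. Select one row for each coset and subtract it from the other rows for that coset. At least $M/2$ rows now have all their entries in $\fp$, so
$$\ord_\fp\Delta\ge M/2.$$

On the other hand $M\le(k+1)^g\le2^{gk}$, so every conjugate of $\Delta$ has absolute value at most $M!\,(gB)^{kM}\le(2^ggB)^{kM}$. Hence
$$\frac M2\sum_{\fp\in\mathcal P}\log N\fp\le\log|N_{L/\Q}\Delta|\le nkM\log(2^ggB).$$
Finally $k\le|\Lambda(mT)|^{1/g}\ll_c|\Lambda(T)|^{1/g}$ by \eqref{doubling}, and $\log(2^ggB)\ll_c\log T$.
\end{proof}

\section{Lower bounds for Galois orbits}\label{orbits}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the notation of \S\ref{cm}, and we may assume that $D$ is large in terms of $g$. We claim that
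\begin{equation}\label{few}
\pi_L(X)\ll[J:J_0]\,D^{-\frac1{2g}}X\qquad\text{for all }X\ge D^{2g}.
\end{equation}
Granting this, Corollary \ref{primes} with $X_0=D^{2g+n}$ gives $[J:J_0]\gg_\eps D^{\frac1{2g}-\eps}$, and the theorem follows from Lemma \ref{index}.

To prove \eqref{few}, fix a prime $\fq$ of $L$ of norm $Q\le X$, and put
$$\Lambda=\ol{r(\fq)},\qquad T=\sqrt{QX}\le X.$$
Let $\fp$ be any prime of norm at most $X$ in the coset $\fq J_0$. Then $r(\fp\fq^{-1})=(\alpha)$ with $\alpha\ol\alpha=N\fp/Q$. The element $w=Q\alpha$ generates $r(\fp)\ol{r(\fq)}$ and satisfies $w\ol w=Q\,N\fp\le T^2$. So $w$ is a nonzero element of $\Lambda(T)$, and by \eqref{vanish} its coordinates lie in $\fp$.

Next we check \eqref{spread}. Write $B=\sqrt{QY}$ with $Y\ge X$. With $\lambda$ as in \eqref{minima} we have $B/\lambda\gg\sqrt{Y/D}\ge\sqrt D$, so Lemma \ref{lattice} applies. Part (a) gives
\begin{equation}\label{count}
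|\Lambda(B)|\asymp Y^g/\sqrt D.
\end{equation}
For $W=0$ condition \eqref{spread} is trivial. If $W$ has codimension $j$ with $1\le j\le g-1$, then by \eqref{simple} and part (b) the number of cosets of $W$ meeting $\Lambda(B)$ is
$$\gg(Y/D)^{j+\frac12}\ge Y^j\gg|\Lambda(B)|^{j/g},$$
where we used $Y\ge D^{2j+1}$. Thus \eqref{spread} holds with $c$ depending only on $g$.

Proposition \ref{det}, together with \eqref{count} for $Y=X$, now gives
$$\sum_{\fp\in\fq J_0,\ N\fp\le X}\log N\fp\ll D^{-\frac1{2g}}X\log X.$$
Each coset of $J_0$ therefore contains $O(D^{-1/(2g)}X)$ primes with $\sqrt X<N\fp\le X$. In all, $L$ has at most $n\sqrt X\le nD^{-1/(2g)}X$ primes of norm at most $\sqrt X$. This proves \eqref{few}.
\end{proof}

\section{The Andr\'e-Oort Conjecture}

For a special point $x\in\A_g$, write $A_x$ for its abelian variety and $R_x$ for the centre of $\End(A_x)$. The reduction of Pila and Tsimerman \cite[Theorem 7.1]{PT} is the following.

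\begin{thm}\label{PTthm}
Suppose that for each $g$ there is $\delta_g>0$ such that all special points $x\in\A_g$ satisfy $|\Gal(\ol\Q/\Q)\cdot x|\gg_g|\Disc(R_x)|^{\delta_g}$. Then Conjecture \ref{AO} holds for every $g$.
\end{thm}

In \cite[\S5]{T} this hypothesis is deduced from Theorem \ref{main} by quoting \cite[Theorem 7.1]{JT}, and we could do the same. However, our argument applies directly to every special point, and this preserves the exponent.

\begin{thm}\label{general}
For every special point $x\in\A_g$ and every $\eps>0$,
$$|\Gal(\ol\Q/\Q)\cdot x|\gg_{g,\eps}|\Disc(R_x)|^{\frac1{2g}-\eps}.$$
\end{thm}

\begin{proof}
Let $d$ be the size of the orbit. The variety $A_x$ is isogenous to a product of powers of simple, pairwise non-isogenous abelian varieties $A_i$, of CM types $(E_i,\Phi_i)$, and $R_x$ is an order in $\prod_iE_i$. For a nonempty set $I$ of indices, let $R_I$ be the image of $R_x$ in $\prod_{i\in I}E_i$, let $2g_I$ be its rank, and put $D_I=|\Disc(R_I)|$. Fix $I$ for which $D_I^{1/g_I}$ is largest. Then $D_I^{1/g_I}\ge|\Disc(R_x)|^{1/g}$, so it suffices to prove that
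$$d\gg_\eps D_I^{\frac1{2g_I}-\eps}.$$
We may assume that $D_I$ is large.

Put $E=\prod_{i\in I}E_i$ and $f=[\Oo_E:R_I]$, so that $D_I=f^2|\Disc(E)|$. Embed $E$ in $\C^{g_I}$ by the $\Phi_i$. Let $L$ be the compositum of the normal closures of the $E_i$ with $i\in I$. As before, its degree $n$ is $O(1)$ and $|\Disc(L)|\le D_I^{n/2}$. Define $r$ factor by factor. Let $J$ now be the group of fractional ideals of $L$ prime to $f$. Let $J_0$ consist of those $\fa\in J$ for which $r(\fa)$ has a generator $\alpha$ with
$$\alpha\ol\alpha=N\fa,\qquad\alpha\in(R_I\otimes\Z_\ell)^\times\ \text{ for all primes }\ell\mid f.$$

\emph{The index of $J_0$.} The moduli space with full level $3$ structure is fine. So $A_x$ has a model with rational $3$-torsion over a number field $K\supset L$ of degree $O(d)$, and all its endomorphisms are then defined over $K$ \cite[Theorem 2.4]{Si}. We apply the Shimura-Taniyama formula \cite[\S13.1, Theorem 1]{Sh} to the simple factors. It says that, for all but finitely many primes $\fP$ of $K$, the Frobenius at $\fP$ is induced by an element of $R_x\otimes\Q$ whose image $\alpha\in E$ generates $r(N_{K/L}\fP)$ and satisfies $\alpha\ol\alpha=N\fP$. For $\ell$ prime to $\fP$ this element is an automorphism of the Tate module $T_\ell A_x$, hence a unit of $R_x\otimes\Z_\ell$. Thus $N_{K/L}\fP\in J_0$ for almost all $\fP$.

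The group $J_0$ also contains every principal ideal $(a)$ with $a\equiv1\bmod f$, as one sees by taking for $\alpha$ the reflex norm of $a$. By class field theory, $J_0$ corresponds to an abelian extension $L'/L$ of degree $[J:J_0]$, and almost all primes of $K$ split completely in $KL'$. Hence $L'\subset K$, and $[J:J_0]\ll d$.

\emph{Counting primes.} We follow Section \ref{orbits}, with $g_I$ and $D_I$ in place of $g$ and $D$. Let $X\ge D_I^{2g_I}$, let $\fq\in J$ be a prime of norm $Q\le X$, and put
$$\Lambda=R_I\cap\ol{r(\fq)},\qquad T=\sqrt{QX}.$$
This lattice agrees with $R_I$ at the primes dividing $f$, and with $\ol{r(\fq)}$ at all other primes. In particular, for each prime $\fp\in\fq J_0$ of norm at most $X$, the vector $w=Q\alpha$ again lies in $\Lambda(T)$ and has its coordinates in $\fp$. The local description also shows that, for nonempty $I'\subset I$, the projection $\Lambda_{I'}$ of $\Lambda$ to $\C^{g_{I'}}$ has covolume $(Q/2)^{g_{I'}}\sqrt{D_{I'}}$. Moreover, $\Lambda$ contains $f\ol{r(\fq)}$. Applying \eqref{minima} to each $E_i$, we find an $\R$-basis of $\C^{g_I}$ in $\Lambda(\lambda)$, with $\lambda\ll\sqrt{QD_I}$, each of whose vectors lies in a single factor $E_i$.

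Let $B=\sqrt{QY}$ with $Y\ge X$. Exactly as in Section \ref{orbits}, Lemma \ref{lattice} gives $|\Lambda(B)|\asymp Y^{g_I}/\sqrt{D_I}$, and it gives \eqref{spread} whenever $\rank(\Lambda\cap W)<2\dim W$. Any other proper subspace $W$ defines a subtorus of $\C^{g_I}/\Lambda$. Since the $A_i$ are simple and pairwise non-isogenous, such a $W$ is the kernel of the projection to $\C^{g_{I'}}$ for some nonempty $I'\subset I$. It is spanned by part of our basis, so every point of $\Lambda_{I'}(B)$ lifts to $\Lambda(B)$. The rest of the basis shows that Lemma \ref{lattice}(a) applies to $\Lambda_{I'}$. The number of cosets of $W$ meeting $\Lambda(B)$ is therefore
$$|\Lambda_{I'}(B)|\gg\frac{Y^{g_{I'}}}{\sqrt{D_{I'}}}\ge\Big(\frac{Y^{g_I}}{\sqrt{D_I}}\Big)^{g_{I'}/g_I}\gg|\Lambda(B)|^{g_{I'}/g_I},$$
where the middle inequality holds by the choice of $I$. So \eqref{spread} holds for all $W$, with $c$ depending only on $g$.

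We apply Proposition \ref{det} to each coset of $J_0$ as before. At most $nf\le n\sqrt X$ primes of $L$ divide $f$, so we obtain
$$\pi_L(X)\ll d\,D_I^{-\frac1{2g_I}}X\qquad\text{for all }X\ge D_I^{2g_I}.$$
Corollary \ref{primes} with $X_0=D_I^{2g_I+n}$ gives the required bound for $d$.
\end{proof}

Theorems \ref{PTthm} and \ref{general} together recover Tsimerman's theorem.

\begin{thm}
Conjecture \ref{AO} is true for every $g\ge1$.
\end{thm}

\end{document}
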